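\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\title[Non-entropic hydrodynamics of zero-range processes]
{Generic failure of the entropy solution as hydrodynamic limit
of flux saturated zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymmetric zero-range process converges under Euler scaling to the
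entropy solution of a scalar conservation law, provided that its jump rate
is nondecreasing. We prove that the monotonicity assumption cannot be
removed. In the totally asymmetric case the convergence fails for an open
and dense set of saturating rates, hence for arbitrarily small perturbations
of every bounded nondecreasing rate. It fails for smooth initial profiles in
local equilibrium, and the macroscopic density even violates the minimum
principle.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We consider the totally asymmetric zero-range process on $\Z$, namely the
Markov process on $\N^\Z$, $\N=\{0,1,\dots\}$, with generator
$$
\mathcal Lf(\eta)=\sum_{i\in\Z}g(\eta_i)\,\big[f(\eta^{i,i+1})-f(\eta)\big].
\leqno{(ZR)}
$$
Here $\eta^{i,i+1}$ is obtained from $\eta$ by moving one particle from $i$
to $i+1$, and the jump rate satisfies
$$
g(0)=0,\qquad g(k)>0\ \text{ for } k\ge1,\qquad
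\lim_{k\to\infty}g(k)=\sup_k g(k)=:g^*<\infty .
\leqno{(A_0)}
$$
We denote by $\cG$ the set of such rates, with the uniform distance. It
contains all bounded nondecreasing rates. For $g\in\cG$ the process has a
product invariant measure at every density $\rho\ge0$, and the corresponding
current $H(\rho)$ is smooth, increasing and bounded. The expected description
on the Euler scale is the Kru\v zkov entropy solution of
$$
\left\{\begin{array}{ll}
u_t+[H(u)]_x=0 & \quad\mbox{in } \R\times(0,\infty)\smallskip\\
u=u_0 & \quad\mbox{in } \R\times\{0\}.
\end{array}\right.\leqno{(CL)}
$$

If $g$ is nondecreasing, the process is \emph{attractive}, and this
description was proven by Rezakhanlou \cite{Re} (see also
\cite{Ro,AV,KL,BGRS}). The proofs rest on an order preserving coupling.
Whether attractiveness can be dispensed with is a long-standing question; we
refer to the introduction of \cite{ESZ} for a discussion and to \cite{Se} for
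a recent survey of hydrodynamic limits. The relative entropy method \cite{Y}
needs no coupling, but stops at the first shock. Compensated compactness goes
beyond shocks if a strongly accelerated symmetric dynamics is added to the
generator \cite{FT}. For decreasing rates, arguments in favour of $(CL)$ are
given in \cite{SH}. Slow sites are known to modify the limit \cite{La,BMRS},
but we are not aware of an earlier example of a translation invariant
zero-range process for which $(CL)$ gives the wrong answer.

The main result of the paper is that the answer to the question is negative,
and generically so. There is an open and dense set of rates $g\in\cG$ for
which the empirical density does not converge to the entropy solution of
$(CL)$, not even along a subsequence (Theorem \ref{main}). In particular,
this happens for rates arbitrarily close to $g(k)=1$ $(k\ge1)$, the rate
which corresponds to the totally asymmetric exclusion process. Moreover, the
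density can fall below its initial minimum on a macroscopic set (Theorem
\ref{minp}), so that no other choice of the flux in $(CL)$ would do. For
suitable rates, the mass found in a certain interval is an arbitrarily small
fraction of the predicted one (Theorem \ref{ratio}).

The view of a concentrated mass as a reservoir comes from the work of Bertsch, Smarrazzo, Terracina and
Tesei \cite{BSTT2,BSTT3} on measure-valued solutions of $(CL)$ with bounded
flux. These authors cut the line at the Dirac masses. Each mass serves as a
boundary datum for the adjacent intervals and evolves by the difference of
the two one-sided fluxes, and the construction restarts whenever a mass is
exhausted. Two of their observations are relevant here: saturation of the
flux limits the speed at which a mass can vary, and the entropy inequalities
do not determine how much it emits \cite[Corollary 3.2 and Remark
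3.2]{BSTT3}. Our argument on the lattice loosely resembles this
scheme. The masses are piles of order $n$ particles, with $n$ large but
fixed. We follow the pile which is being filled, and restart at the
next site when it is full.

The mechanism can be outlined as follows. Let $g(k)=b+G(k/n)$, where $G$
takes successively the values
$$
1\ \text{(barrier)},\qquad 0\ \text{(well)},\qquad B\ \text{(burst)},
\qquad 1,\qquad K\ \text{(saturation)},
$$
and $1\ll B\ll K$. In equilibrium the barrier keeps the sites out of the
well, so a dilute state can carry a current larger than $b$. Accordingly, in
the entropy solution a dense region which invades the vacuum is preceded by a
precursor carrying such a current. In the particle system, the pile at the
edge of the dense region goes through the burst zone just after its filling
starts. The burst pushes its right neighbour over the barrier and into the
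well. For the rest of the filling this neighbour stores the surplus and emits
only at rate $b$. The precursor therefore receives too few particles.

Since $n$ is fixed, this scenario breaks down at a positive fraction of the
sites, and nothing is known about the law of the process near the front. We
need an estimate which holds whatever the surrounding configuration may be.
Saturation provides it. A pile cannot grow faster than at the saturated rate,
whereas a lower bound for the current (Section \ref{satu}) shows that on
average it grows almost that fast. Hence most piles grow almost linearly in
time, which determines what they emit (Section \ref{fill}). The mass balances
of the successive piles are summed in Section \ref{front}. In Section
\ref{fail} the outcome is compared with the estimates for $(CL)$ of Section
\ref{equi}.

For deterministic equations it is well known that non-monotone approximations
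may select non-entropic shocks \cite{HHL,LF}. Lattice interfaces which advance
by successive phase transitions of single sites were studied in \cite{HH}.
The auxiliary probabilistic tools used below (height functions, exponential
moments and martingale estimates) are standard.

\section{Preliminaries}\label{preli}

Let $g\in\cG$. Attach to the sites independent Poisson point processes of
unit intensity on $(0,\infty)\times(0,g^*)$. A point $(s,\xi)$ at $i$
produces a jump from $i$ to $i+1$ if $\xi<g(\eta_i(s^-))$. This defines the
process $\eta(s)$, with right continuous paths, for every initial
configuration; we denote its filtration by $(\cF_s)$. If two processes built
from the same points agree initially to the right of $i$, then up to time $s$
they have the same occupation numbers and jumps to the right of $i+\Pi(s)$,
where $\Pi$ is a Poisson process of rate $g^*$.

Let $J_i(s)$ be the number of jumps from $i$ to $i+1$ up to time $s$. Then
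$$
M_i(s):=J_i(s)-\int_0^s g(\eta_i(r))\,dr
$$
is a square integrable martingale, and $d\langle M_i\rangle\le g^*ds$. The
\emph{height function} is defined by
\begin{equation}\label{height}
h_0(0)=0,\qquad h_{i-1}(s)-h_i(s)=\eta_i(s),\qquad h_i(s)=h_i(0)+J_i(s).
\end{equation}
It is nonincreasing in $i$ and nondecreasing in $s$.

Set $g(k)!:=g(1)\cdots g(k)$, $g(0)!:=1$, and for $0\le\mu<g^*$
$$
Z(\mu):=\sum_{k\ge0}\frac{\mu^k}{g(k)!},\qquad
\nu_\mu(k):=\frac{\mu^k}{Z(\mu)\,g(k)!},\qquad
R(\mu):=\sum_{k\ge0}k\,\nu_\mu(k).
$$
The product measure with marginal $\nu_\mu$ is invariant, and $g$ has mean
$\mu$ under $\nu_\mu$ (see \cite{A} and \cite[Chapter 2]{KL}). By $(A_0)$,
$Z(\mu)\to\infty$ as $\mu\to g^*$. Hence $R$ is a smooth increasing bijection
of $[0,g^*)$ onto $[0,\infty)$, with $R'>0$. The flux in $(CL)$ is
$H:=R^{-1}$.

\begin{lem}\label{stat}
For the stationary process with marginal $\nu_\mu$ there holds
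$J_0(s)/s\to\mu$ in probability as $s\to\infty$.
\end{lem}

\begin{proof}
Let $l=\lceil\sqrt s\,\rceil$. By \eqref{height},
$\E|J_i(s)-J_0(s)|\le2lR(\mu)$ for $1\le i\le l$. Moreover
$\E|M_i(s)|\le\sqrt{g^*s}$, and
$\E\big|l^{-1}\sum_{i=1}^lg(\eta_i(r))-\mu\big|\le g^*/\sqrt l$ for every
$r$. Averaging over $i=1,\dots,l$ gives $\E|J_0(s)-\mu s|=o(s)$.
\end{proof}

For $u_0\in L^\infty(\R)$, $u_0\ge0$, problem $(CL)$ has a unique bounded
entropy solution \cite{K}. We shall only use that entropy solutions are weak
solutions, that ordered data give ordered solutions, and that perturbations
travel with speed at most $\max|H'|$, the maximum being taken over the range
of the data.

\section{Results}\label{resu}

Given a sequence $\eta^N$ of processes with rate $g$, the empirical density
on the Euler scale is the random measure
$$
u^N_t:=\frac1N\sum_{i\in\Z}\eta^N_i(Nt)\,\delta_{i/N}.
$$

\begin{definition}
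Let $u_0\in L^\infty(\R)$, $u_0\ge0$. The sequence $\eta^N$ is
\emph{associated with} $u_0$ if $\int f\,du^N_0\to\int fu_0\,dx$ in
probability for all $f\in C_c(\R)$. If $u_0$ is piecewise continuous, we say
that $\eta^N$ starts from \emph{local equilibrium} with profile $u_0$ if the
variables $\eta^N_i(0)$ are independent, with laws $\nu_{H(u_0(i/N))}$.
\end{definition}

A sequence which starts from local equilibrium is associated with its
profile.

\begin{theorem}\label{main}
There is an open and dense set $\cO\subseteq\cG$ such that for every
$g\in\cO$ there exist positive constants $\rho^*$, $c$ and $v<V$ with the
following property. Let $t>0$, and let $u_0\in L^\infty(\R)$, $u_0\ge0$,
satisfy
$$
u_0\ge\rho^*\ \text{ in }(-Vt,0),\qquad\int_0^{Vt}u_0\,dx\le ct .
\leqno{(A_1)}
$$
Let $u$ be the entropy solution of $(CL)$, and set $I_t:=(vt,Vt]$. Then for
every sequence associated with $u_0$
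$$
\lim_{N\to\infty}\PP\Big(u^N_t(I_t)\le\int_{I_t}u(x,t)\,dx-ct\Big)=1 .
$$
In particular, no subsequence of $u^N_t$ converges to $u(x,t)\,dx$.
\end{theorem}

Assumption $(A_1)$ is satisfied for all $t>0$ by the Riemann datum
$\rho^*\chi_{(-\infty,0)}$. For any given $t$ it is also satisfied by smooth
data with compact support. The next result shows that the vacuum plays no
role.

\begin{theorem}\label{minp}
The set $\cO$ and the constants in Theorem \ref{main} can be chosen so that
for every $g\in\cO$ there is $\rho\in(0,\rho^*)$ with the following property.
Let $t>0$, and let $u_0\ge\rho$ be bounded and piecewise continuous, with
$$
u_0\ge\rho^*\ \text{ in }(-Vt,0),\qquad u_0=\rho\ \text{ in }(vt,\infty),
\qquad\int_0^\infty(u_0-\rho)\,dx\le ct .
\leqno{(A_2)}
$$
If $\eta^N$ starts from local equilibrium with profile $u_0$, then
$$
\lim_{N\to\infty}\PP\big(u^N_t(I_t)\le\rho\,|I_t|-ct\big)=1 .
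$$
\end{theorem}

There are smooth nonincreasing profiles which satisfy $(A_2)$. Since entropy
solutions obey the minimum principle whatever the flux, we obtain:

\begin{corollary}
For every $g\in\cO$ there is a smooth, bounded, nonincreasing and strictly
positive profile such that, starting from local equilibrium, the empirical
density does not converge to the entropy solution of
$u_t+[\tilde H(u)]_x=0$ for any locally Lipschitz function $\tilde H$.
\end{corollary}

The relative size of the discrepancy need not be small.

\begin{theorem}\label{ratio}
For every $\theta>0$ there exist $g\in\cG$ and positive constants $\rho^*$,
$c$ and $v<V$ such that, under assumption $(A_1)$,
$\int_{I_t}u(x,t)\,dx>0$ and every sequence associated with $u_0$ satisfies
$$
\lim_{N\to\infty}\PP\Big(u^N_t(I_t)\le\theta\int_{I_t}u(x,t)\,dx\Big)=1 .
$$
\end{theorem}

Let us describe the rates. Fix $b>0$, integers $B\ge10$ and $k_0\ge1$, and
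numbers $g_0(1),\dots,g_0(k_0)\in(0,b]$; set $g_0(0):=0$ and $K:=B^5$. For
integers $n\ge k_0$ define
\begin{equation}\label{rates}
G(y):=\begin{cases}
1&\text{if }0\le y\le1,\\
0&\text{if }1<y\le12,\\
B&\text{if }12<y\le4K/B,\\
1&\text{if }4K/B<y\le K,\\
K&\text{if }y>K,
\end{cases}
\qquad
\hat g_n(k):=\begin{cases}
g_0(k)&\text{if }k\le k_0,\\
b+G(k/n)&\text{if }k>k_0 .
\end{cases}
\end{equation}
Clearly $\hat g_n\in\cG$. We set $\rho^*:=(K+1)n$ and consider rates such
that
\begin{equation}\label{ball}
g\in\cG,\qquad\|g-\hat g_n\|_\infty<1/n .
\end{equation}
In particular $g^*\le b+K+1$. The above theorems will be deduced from the
following bound for the current, in which $t$ denotes the microscopic time.

\begin{theorem}\label{bound}
For every $v>0$ there exists $n_0$ such that, if $n\ge n_0$ and $g$ satisfies
\eqref{ball}, then
$$
\lim_{t\to\infty}\PP\Big(h_{\lfloor vt\rfloor}(t)\le
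\Big(b+\frac{24}B\Big)t\Big)=1 .
$$
The limit is uniform with respect to the initial configurations which satisfy
\begin{equation}\label{init}
h_i(0)+\rho^*i\ge-t\quad\text{for }-\lfloor vt\rfloor\le i\le0,
\qquad h_{\lfloor vt\rfloor}(0)\ge-t .
\end{equation}
\end{theorem}

\begin{remark}
The rate is fixed before the limit $N\to\infty$ is taken. We do not prove
that $u^N_t$ has a limit. The proof suggests that the limit points contain an
undercompressive shock in the sense of \cite{LF}, but this is neither claimed
nor used. The construction needs several changes of monotonicity of $g$, and
says nothing about decreasing rates such as those in \cite{SH}.
\end{remark}

\section{Problem $(CL)$: the precursor}\label{equi}

Set
$$
\mu_b:=(b+1)^{1/12}\,b^{11/12}\in(b,b+1).
$$
We first show that any current below $\mu_b$ is carried by an equilibrium
whose density remains bounded as $n\to\infty$.

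\begin{lem}\label{dilute}
Let $0<\mu<\mu_b$. There exists $C_\mu$, independent of $n$, such that
$R(\mu)\le C_\mu$ for all large $n$ and all $g$ which satisfy \eqref{ball}.
\end{lem}

\begin{proof}
The numbers $b+G(l/n)$, $1\le l\le k$, are not smaller than $b$, and at least
$k/12$ of them are not smaller than $b+1$. Hence
$$
\hat g_n(k)!\ge c_0\,\mu_b^k\quad\text{for all }k,\qquad
c_0:=\prod_{l=1}^{k_0}\frac{g_0(l)}{b+1}.
$$
Fix $\mu'\in(\mu,\mu_b)$. Since $\hat g_n(k)$, $k\ge1$, is bounded away from
zero uniformly in $n$, for large $n$ there holds
$g\ge(\mu'/\mu_b)\hat g_n$. Thus $g(k)!\ge c_0(\mu')^k$. Since
$Z(\mu)\ge1$, we obtain
$R(\mu)\le c_0^{-1}\sum_kk(\mu/\mu')^k=:C_\mu$.
\end{proof}

\begin{lem}\label{prec}
Let $\rho,t>0$, $0<v<V$ and $V\ge\max_{[0,\rho]}|H'|$. Let
$u_0\in L^\infty(\R)$, $u_0\ge\rho\,\chi_{(-Vt,0)}$. Then the entropy
solution of $(CL)$ satisfies
$$
\int_{vt}^{Vt}u(x,t)\,dx\ge\big[H(\rho)-v\rho\big]\,t .
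$$
\end{lem}

\begin{proof}
Let $w$ be the entropy solution with data $w_0=\rho\,\chi_{(-\infty,0)}$. For
$x>0$ the function $w(\cdot,t)$ coincides with the solution with data
$\rho\,\chi_{(-Vt,0)}$, so $u(x,t)\ge w(x,t)$ for a.e.\ $x>0$. Moreover
$0\le w\le\rho$, $w(\cdot,t)=w_0$ outside $[-Vt,Vt]$, and conservation of
mass gives
\[
H(\rho)\,t=\int_\R[w(x,t)-w_0(x)]\,dx\le\rho\,vt+\int_{vt}^{Vt}w(x,t)\,dx .
\qedhere
\]
\end{proof}

\section{Problem $(ZR)$: saturation of the current}\label{satu}

In Sections \ref{satu}--\ref{front} we prove Theorem \ref{bound}. We fix
$v>0$, assume \eqref{ball}, and start from a deterministic configuration
which satisfies \eqref{init}. How large $n$ must be depends only on $b$, $B$,
$k_0$ and $v$. An event holds \emph{with high probability} if, for fixed $n$
and $g$, its probability tends to $1$ as $t\to\infty$, uniformly with respect
to such configurations.

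\begin{prop}\label{lower}
If $n$ is large, then with high probability
\begin{equation}\label{low}
h_i(t)+\rho^*i\ge(b+K-2)\,t\qquad\text{for all }0\le i\le\lfloor vt\rfloor .
\end{equation}
\end{prop}

\begin{proof}
Set $\alpha:=n^{-1/2}$, $q:=e^{-\alpha n}$,
$\kappa:=(b+K-1/n)(1-e^{-\alpha})$, $i_0:=-\lfloor vt\rfloor$, and
$$
Y_i(s):=\exp\{-\alpha\,[h_i(s)+\rho^*i]\}.
$$
By \eqref{init} and the monotonicity of $h$, there holds
$Y_i(s)\le e^{\alpha t}$ for $|i|\le\lfloor vt\rfloor$ and all $s\ge0$. If
$\eta_i\le Kn$, then $Y_i\le qY_{i-1}$ by \eqref{height}. If $\eta_i>Kn$,
then $g(\eta_i)\ge b+K-1/n$. Therefore
$$
\frac d{ds}\E Y_i=-(1-e^{-\alpha})\,\E[g(\eta_i)Y_i]
\le-\kappa\,(\E Y_i-q\,\E Y_{i-1}).
$$
The functions
$$
f_i(s):=e^{\alpha t}\big(e^{-\kappa(1-q)s}+q^{\,i-i_0}\big)
$$
satisfy $f_i'=-\kappa(f_i-qf_{i-1})$, $f_i(0)\ge e^{\alpha t}$ and
$f_{i_0}\ge e^{\alpha t}$. By induction on $i$, $\E Y_i\le f_i$ for
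$|i|\le\lfloor vt\rfloor$.

Since $\kappa(1-q)/\alpha\to b+K$ as $n\to\infty$, we may assume that
$\kappa(1-q)\ge\alpha(b+K-\frac12)$ and $nv\ge2(b+K)$. Then for large $t$ and
$0\le i\le\lfloor vt\rfloor$
$$
\E Y_i(t)\le2\exp\{-\alpha(b+K-\tfrac32)\,t\}.
$$
By Markov's inequality, \eqref{low} fails with probability at most
$2(vt+1)e^{-\alpha t/2}$.
\end{proof}

\section{Problem $(ZR)$: filling of a single site}\label{fill}

Define the stopping times
$$
T_0:=0,\qquad T_i:=\inf\{s\ge T_{i-1}\,|\,\eta_i(s)\ge Kn\},\qquad
t_i:=\min\{T_i,t\},
$$
with $\inf\emptyset=\infty$. We say that site $i\ge1$ is being filled during
$[t_{i-1},t_i)$. Measuring both mass and time in units of $n$, we set
\begin{gather*}
L_i:=\frac{t_i-t_{i-1}}n,\qquad
a_i:=\min\Big\{\frac{\eta_i(t_{i-1})}n,K\Big\},\qquad
d_i:=L_i-1+\frac{a_i}K,\\
e_i:=\frac1n\int_{t_{i-1}}^{t_i}\big[\hat g_n(\eta_i(s))-b\big]\,ds .
\end{gather*}
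Thus $L_i$ is the duration of the filling, $a_i$ is the mass initially found
at $i$, and $d_i$ is the delay with respect to growth at rate $K$. The
quantity $e_i$ is the emission in excess of the rate $b$. We write
$d_i^\pm:=\max\{\pm d_i,0\}$. Since $G\le B$ in $[0,K]$,
\begin{equation}\label{crude}
e_i\le BL_i\le B(1+d_i^+).
\end{equation}
The size of the noise is measured by
$$
\omega_i:=\frac{k_0+4}n+\frac2n\sum_{l=i-1}^{i+1}
\sup\big\{|M_l(s)-M_l(t_{i-1})|\ \big|\
t_{i-1}\le s\le\min\{t_i,t_{i-1}+2n\}\big\}.
$$

The following estimate holds path by path. It says that the excess emitted by
site $i$ is found again at $i+1$ when the filling of that site starts. A site
which is already beyond the well at the start of its filling may miss the
burst. The resulting loss is charged to the mass found there, by means of the
function
$$
\phi(a):=6\,\chi_{(12,\infty)}(a),\qquad\text{which satisfies}\quad
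a-\phi(a)\ge\min\{a,6\}\quad(a\ge0).
$$

\begin{prop}\label{single}
If $i\ge1$ and $T_i\le t$, then $d_i\ge-\omega_i$ and
\begin{equation}\label{bal}
e_i-a_{i+1}+\phi(a_{i+1})-\phi(a_i)\le\frac8B+2B^3\,(d_i^++\omega_i).
\end{equation}
\end{prop}

\begin{proof}
We drop the index $i$ from $L,a,d,e,\omega$. If $L=0$, then $a=K$, $d=e=0$
and there is nothing to prove. Let $L>0$. For $0\le s\le L$ set
$$
y(s):=\frac{\eta_i(t_{i-1}+ns)}n,\qquad
z(s):=\frac{\eta_{i+1}(t_{i-1}+ns)}n .
$$
Then $y(0)=a$, $y<K$ in $[0,L)$, $y(L)=K$ and $a_{i+1}=\min\{z(L),K\}$. Let
$\gamma_-(s)$, $\gamma(s)$, $\gamma_+(s)$ be the values of $\hat g_n-b$ at
the sites $i-1$, $i$, $i+1$ at time $t_{i-1}+ns$, so that $e=\int_0^L\gamma$.
By \eqref{rates}, and since $\omega\ge k_0/n$,
\begin{equation}\label{gam}
\gamma_-\le K,\qquad\gamma_+\le G(z),\qquad\gamma\le G(y),\qquad
\gamma=G(y)\ge0\ \text{ if }y>\omega .
\end{equation}
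By \eqref{ball} and the definition of $\omega$, for
$0\le s\le s'\le\min\{L,2\}$ the two mass balances read
\begin{equation}\label{ode}
\Big|y(s')-y(s)-\int_s^{s'}(\gamma_--\gamma)\Big|\le\omega,\qquad
\Big|z(s')-z(s)-\int_s^{s'}(\gamma-\gamma_+)\Big|\le\omega .
\end{equation}
The jumps of $y$ and $z$ have size $1/n\le\omega$.

\smallskip
\noindent$(i)$ \emph{The pile cannot grow faster than $K$.} We claim that
\begin{equation}\label{rise}
y(s')\le y(s)+K(s'-s)+3\omega\qquad(0\le s\le s'\le\min\{L,2\}).
\end{equation}
If $y>\omega$ in $(s,s')$, this follows from \eqref{gam}--\eqref{ode}.
Otherwise, let $\sigma$ be the supremum of the times in $(s,s')$ at which
$y\le\omega$. Then $y(\sigma)\le2\omega$, and we apply
\eqref{gam}--\eqref{ode} in $[\sigma,s']$.

If $L\le2$, then \eqref{rise} with $s=0$, $s'=L$ gives
$d\ge-3\omega/K\ge-\omega$. If $L>2$, then $d>0$. This proves the first
statement.

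\smallskip
\noindent$(ii)$ \emph{Large delay or large noise.} Set $\delta:=B^{-2}$. The
left-hand side of \eqref{bal} is at most $e$. If $d^++\omega\ge\delta$, then
by \eqref{crude} $e\le2B^3(d^++\omega)$, and \eqref{bal} follows. From now on
we assume that $d\le\delta$ and $\omega\le\delta$. In particular
$L\le1+\delta<2$.

\smallskip
\noindent$(iii)$ \emph{The pile grows linearly.} Apply \eqref{rise} in
$[0,s]$ and in $[s,L]$. Since $y(L)=K$ and $KL=Kd+K-a$, we get
\begin{equation}\label{lin}
a+Ks-2\delta K\le y(s)\le a+Ks+3\delta\qquad(0\le s\le L).
\end{equation}
Set $\beta:=4/B$. For $\beta+2\delta<s<L$ there holds $4K/B<y(s)<K$, whence
$\gamma(s)=1$. It follows that
\begin{equation}\label{six}
e\le B(\beta+2\delta)+L\le6 .
\end{equation}
If $a>12$, then $\phi(a)=6$ and the left-hand side of \eqref{bal} is
nonpositive.

Let $a\le12$. Then $L\ge1-\delta-12/K>\beta$. Since $\delta K=B^3$, from
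\eqref{lin} and \eqref{gam} we obtain
\begin{equation}\label{burst}
\gamma=B\ \text{ in }(3\delta,\beta-3\delta),\qquad
\gamma\ge0\ \text{ in }(3\delta,L).
\end{equation}
In view of \eqref{six} and the inequality
$a_{i+1}-\phi(a_{i+1})\ge\min\{z(L),6\}$, it remains to prove that
\begin{equation}\label{keep}
z(L)\ge e-8/B .
\end{equation}

\noindent$(iv)$ \emph{The neighbour retains the excess.} Suppose first that
$z>12$ at some time in $[3\delta,L]$, and let $\sigma$ be the supremum of
such times. Then $z(\sigma)\ge12-\omega$, and $\gamma_+\le1$ in $(\sigma,L)$.
By \eqref{ode} and \eqref{burst}, $z(L)\ge12-2\omega-L\ge6\ge e$.

Suppose now that $z\le12$ in $[3\delta,L]$, so that $\gamma_+\le1$ in this
interval. Set $s_1:=\beta-3\delta$. By \eqref{ode} and \eqref{burst},
$$
z(s_1)\ge(B-1)(\beta-6\delta)-\delta\ge3 .
$$
As long as $z$ remains in $(1,12]$ there holds $\gamma_+\le0\le\gamma$. If
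there were a first time $s\in(s_1,L]$ with $z(s)\le1$, then \eqref{ode} would
give $z(s)\ge z(s_1)-\omega>1$, which is absurd. Hence $\gamma_+\le0$ in
$[s_1,L]$. Applying \eqref{ode} in $[3\delta,L]$ we conclude that
$$
z(L)\ge\int_{3\delta}^L\gamma-\beta-\omega
\ge e-3\delta B-\beta-\delta\ge e-\frac8B .
$$
This proves \eqref{keep}, and the result follows.
\end{proof}

\section{Problem $(ZR)$: the current across the front}\label{front}

\begin{proof}[Proof of Theorem \ref{bound}]
Set $S:=t/n$ and $m:=\lceil(b+K+4)S\rceil$. If $n$ is large, then
$m\le\lfloor vt\rfloor$ for all large $t$. The position of the front at time
$t$ is
$$
X:=\inf\{i\ge1\,|\,T_i>t\}.
$$

\noindent$(i)$ \emph{Estimates of the noise.} Each of the sums
\begin{equation}\label{mart}
\sum_{i=1}^m[M_{i-1}(t_i)-M_{i-1}(t_{i-1})],\qquad
\sum_{i=1}^m[M_i(t_i)-M_i(t_{i-1})]
\end{equation}
has orthogonal terms, and its second moment is at most $g^*t$. Hence with
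high probability both sums are at most $t^{2/3}$ in absolute value.

The variable $\omega_i$ is $\cF_{t_i}$-measurable. By Doob's inequality,
$\E[\omega_i^2\,|\,\cF_{t_{i-1}}]\le C^2/n$, where $C$ depends only on $b$,
$B$ and $k_0$. Thus $\E[\omega_i\,|\,\cF_{t_{i-1}}]\le C/\sqrt n$, and
$\sum_{i\le m}(\omega_i-\E[\omega_i\,|\,\cF_{t_{i-1}}])$ has variance at most
$mC^2/n$. Therefore, if $n$ is large, with high probability
\begin{equation}\label{noise}
\sum_{i=1}^m\omega_i\le\frac{2Cm}{\sqrt n}\le\frac SK .
\end{equation}
In the rest of the proof we assume that these bounds and \eqref{low} hold,
and that $t$ is large.

\smallskip
\noindent$(ii)$ \emph{There holds $X\le m$.} Otherwise $T_m\le t$, and by
\eqref{height}
$$
Knm\le\sum_{i=1}^m\eta_i(t_i)
=\sum_{i=1}^m[J_{i-1}(t_i)-J_{i-1}(t_{i-1})]-h_m(t_m)
\le g^*t+t^{2/3}+t .
$$
Here we used $h_m(t_m)\ge h_{\lfloor vt\rfloor}(0)\ge-t$. Since
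$g^*\le b+K+1$, this contradicts $nm\ge(b+K+4)t$. In particular,
\begin{equation}\label{mono}
h_{\lfloor vt\rfloor}(t)\le h_X(t).
\end{equation}

\noindent$(iii)$ \emph{Mass balance along the front.} By \eqref{height},
$$
h_i(t_i)-h_{i-1}(t_{i-1})=J_i(t_i)-J_i(t_{i-1})-\eta_i(t_{i-1}).
$$
We sum over $1\le i\le X$. Since $t_X=t$, the terms with $i>X$ in
\eqref{mart} vanish. Using \eqref{ball} we get
\begin{equation}\label{sum}
h_X(t)\le\Big(b+\frac1n\Big)t+t^{2/3}+nD,\qquad
D:=\sum_{i=1}^X(e_i-a_i).
\end{equation}
We claim that
\begin{equation}\label{claim}
D\le\frac{22}B\,S+2B^3+B .
\end{equation}
If $n\ge B$, the theorem follows from \eqref{mono}--\eqref{claim}.

\smallskip
\noindent$(iv)$ \emph{The total delay is small.} To prove \eqref{claim} we
may assume that $D\ge0$. Since $\sum_{i\le X}L_i=S$, from \eqref{crude} we
obtain
$$
\sum_{i=1}^Xa_i\le\sum_{i=1}^Xe_i\le BS,\qquad D\le BS .
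$$
Then \eqref{sum} gives $h_X(t)\le(b+B+2)t$. Comparing with \eqref{low} for
$i=X$, we find $(K+1)X\ge(K-B-4)S$. Hence $S-X\le(B+5)S/K$, and
\begin{equation}\label{delay}
\sum_{i=1}^Xd_i=S-X+\frac1K\sum_{i=1}^Xa_i\le\frac{2B+5}K\,S .
\end{equation}
By Proposition \ref{single}, $d_i\ge-\omega_i$ for $i<X$, whereas
$d_X\ge-1$ by definition. Thus $\sum_{i\le X}d_i^-\le S/K+1$ by
\eqref{noise}. From this inequality, \eqref{noise} and \eqref{delay} it
follows that
\begin{equation}\label{small}
\sum_{i=1}^X(d_i^++\omega_i)\le\frac{3B}K\,S+1,\qquad
X\le S+\frac{B+1}K\,S+1\le2S .
\end{equation}

\noindent$(v)$ \emph{Conclusion.} There holds
$$
D=\sum_{i=1}^{X-1}\big[e_i-a_{i+1}+\phi(a_{i+1})-\phi(a_i)\big]
+e_X-\phi(a_X)-[a_1-\phi(a_1)] .
$$
The last two terms are nonpositive. We estimate the sum by \eqref{bal} and
$e_X$ by \eqref{crude}. Using \eqref{small} and $K=B^5$, we obtain
$$
D\le\frac{8X}B+2B^3\sum_{i=1}^X(d_i^++\omega_i)+B
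\le\frac{16}B\,S+\frac6B\,S+2B^3+B .
$$
This is \eqref{claim}, and the proof is complete.
\end{proof}

\section{Failure of the entropy solution}\label{fail}

In this section we prove Theorems \ref{main}, \ref{minp} and \ref{ratio}.
Here $t$ is again the macroscopic time. Suppose that $b$, $B$, $\mu$ and $c$
satisfy
\begin{equation}\label{par}
j:=b+\frac{24}B,\qquad0<c\le\frac14,\qquad j+4c\le\mu<\mu_b .
\end{equation}
Fix $k_0$ and $g_0$ as in Section \ref{resu}, and set $v:=c/C_\mu$. Since
$C_\mu$ does not depend on $n$, we can now choose $n$ so large that Lemma
\ref{dilute} and Theorem \ref{bound} apply, and that $\rho^*>C_\mu$. For $g$
as in \eqref{ball} set
$$
\rho:=R(\mu),\qquad V:=v+g^*+\max_{[0,\rho]}H'.
$$
Then $0<\rho<\rho^*$, $H(\rho)=\mu$ and $v\rho\le c$.

\begin{prop}\label{final}
With the above choices the following holds.

\noindent$(i)$ Under assumption $(A_1)$,
$\int_{I_t}u(x,t)\,dx\ge(\mu-c)t$. On the other hand, for every sequence
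associated with $u_0$,
$$
\lim_{N\to\infty}\PP\big(u^N_t(I_t)\le(j+2c)\,t\big)=1 .
$$
\noindent$(ii)$ The conclusion of Theorem \ref{minp} holds under assumption
$(A_2)$.
\end{prop}

\begin{proof}
The estimate of $u$ follows from Lemma \ref{prec}. Below, $o(1)$ denotes
random variables which tend to zero in probability as $N\to\infty$.

Let $h$ be the height function of $\eta^N$. The monotone functions
$x\mapsto h_{\lfloor Nx\rfloor}(0)/N$ converge in probability to the
continuous function $-\int_0^xu_0$, and therefore they do so locally
uniformly. Under either $(A_1)$ or $(A_2)$ there holds $u_0\ge\rho^*$ in
$(-vt,0)$ and $\int_0^{vt}u_0\le2ct<t$. Hence, with probability tending to
$1$, the configuration $\eta^N(0)$ satisfies \eqref{init} with $Nt$ in place
of $t$. Conditioning on $\eta^N(0)$ and using Theorem \ref{bound}, we obtain
$h_{\lfloor Nvt\rfloor}(Nt)\le jNt$ with probability tending to $1$. By
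\eqref{height},
\begin{equation}\label{mass}
\begin{aligned}
u^N_t(I_t)&=\frac{h_{\lfloor Nvt\rfloor}(Nt)-h_{\lfloor NVt\rfloor}(Nt)}N\\
&\le jt+\int_0^{Vt}u_0\,dx-\frac{J_{\lfloor NVt\rfloor}(Nt)}N+o(1).
\end{aligned}
\end{equation}
Since the current is nonnegative, claim $(i)$ follows.

In case $(ii)$, couple $\eta^N$ with the stationary process with marginal
$\nu_\mu$, so that they agree initially to the right of $Nvt$. Since
$V-v>g^*$, with probability tending to $1$ they have the same current at
$\lfloor NVt\rfloor$ up to time $Nt$. By Lemma \ref{stat} and translation
invariance, $J_{\lfloor NVt\rfloor}(Nt)/N=\mu t+o(1)$. Moreover,
$$
\int_0^{Vt}u_0\,dx\le\rho\,|I_t|+\rho\,vt+ct\le\rho\,|I_t|+2ct .
$$
Then \eqref{mass} and \eqref{par} give
$u^N_t(I_t)\le\rho\,|I_t|-2ct+o(1)$, whence the claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{minp}]
Let $\cO$ be the interior in $\cG$ of the set of rates for which the
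conclusions of both theorems hold, with some common choice of the constants.
We must prove that $\cO$ is dense. Multiplying $g$ by a positive number
amounts to the same linear change of time in $(ZR)$ and $(CL)$, and only
rescales $c$, $v$ and $V$. Hence $\cO$ is invariant under such
multiplications, and it suffices to approximate a rate $\bar g\in\cG$ with
$\sup\bar g=1$.

Let $\epsilon>0$. Choose
$$
B=2400,\qquad b\ge\max\Big\{1,\frac K\epsilon\Big\},\qquad
\mu=b+\frac1{20},\qquad c=\frac1{100}.
$$
Then $j+4c=\mu$. Moreover, since $b\ge1$,
$$
\mu_b-b\ge\frac b{12}\log\Big(1+\frac1b\Big)\ge\frac{\log2}{12}>\frac1{20},
$$
so \eqref{par} is satisfied. Choose $k_0$ such that $\bar g(k)\ge1-\epsilon$
for $k>k_0$, and set $g_0(k):=b\,\bar g(k)$ for $k\le k_0$. Since
$j+2c\le(\mu-c)-c$, Proposition \ref{final} shows that, for $n$ large, both
theorems hold for every $g$ in the ball \eqref{ball}. Thus
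$\hat g_n\in\cO$, and $\hat g_n/b\in\cO$ as well. Finally,
$$
\|\hat g_n/b-\bar g\|_\infty\le\epsilon+K/b\le2\epsilon ,
$$
and the result follows from the arbitrariness of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratio}]
We may assume that $\theta\le\frac12$. Since $\mu_b/b\to\infty$ as
$b\to0^+$, there is $b\in(0,\frac14]$ such that
$\mu:=(1+4/\theta)\,b<\mu_b$. Take $c=b$, an integer $B\ge24/b$, $k_0=1$ and
$g_0(1)=b$. Then $j\le2b$, condition \eqref{par} is satisfied, and
$$
j+2c\le4b=\theta\,(\mu-c).
$$
The conclusion follows from Proposition \ref{final}-$(i)$, with
$g=\hat g_n$ and $n$ large.
\end{proof}

\end{document}
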